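# The variance of factorization functions in short intervals, uniformly in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rodgers evaluated the variance of a factorization function over short intervals in $\mathbb F_q[T]$, for fixed degree $n$ and $q\to\infty$. For odd $q$ we extend his formula to an explicit expansion in powers of $1/q$, with an error that saves a power of the number of intervals and depends explicitly on $n$. For intervals of length at most $q^{(1-\varepsilon)n}$, his formula then holds for all bounded factorization functions once $q$ exceeds a power of $n$. For functions built from Young diagrams with bounded Durfee square, we obtain asymptotics over a fixed large field as $n\to\infty$.

## 1. Historical background and motivation

Good and Churchhouse conjectured that sums of $\mu$ over intervals of length $H=X^\delta$ near $X$ have variance asymptotic to $6H/\pi^2$. For $\Lambda$, Goldston and Montgomery conjectured $H\log(X/H)$. Keating and Rudnick [KR] began the study of such questions over large finite fields, using an equidistribution theorem of Katz [Ka1].

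Let $\mathcal M_n$ denote the monic polynomials of degree $n$ in $\mathbb F_q[T]$, and let $V_h(a)$ be the variance of $\sum_{\deg(g-f)\le h}a(g)$ over $f\in\mathcal M_n$. Throughout, $p$ is the characteristic and
$$H=q^{h+1},\qquad m=n-h-1,\qquad N=m-1.$$
In the notation recalled in section 2, the general result is the following.

**Theorem 1.1** (Rodgers [Ro, Thm. 3.1]). *Fix a factorization function $a$ and $0\le h\le n-5$. Then*
$$V_h(a)=H\Big(\sum_{\lambda_1\le N}|\hat a_\lambda|^2+O_{a,n}(q^{-1/2})\Big).$$

The closer analogue of the integer conjectures keeps $q$ fixed and lets $n$ grow, and there Theorem 1.1 gives no information. Hast and Matei [HM] interpreted its main term cohomologically. Sawin [Sa1] proved nearly square-root cancellation in individual intervals in large characteristic, which bounds the variance from above. In [Sa2] he derived the moments of the relevant $L$-functions from a cohomological vanishing hypothesis, which he verified for certain unbalanced moments. For quadratic characters, moments and ratios over a fixed large field are known through homological stability [BDPW, MPPR, Wa]. Those proofs pass through characteristic zero, whereas the characters that detect short intervals are wildly ramified.

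We evaluate the average of every irreducible character of $PU(N)$ over this wild family, with a power saving (Theorem 8.2). This is a numerical form of Sawin's hypothesis, and it yields the results of section 3.

The decomposition into irreducible characters follows [Sa2]. The induction in section 8, including its twist by a determinant, is modelled on the uniform stability argument of Miller, Patzt, Petersen and Randal-Williams [MPPR]. Section 9 is an equivariant version of an argument of Bombieri [Bo].

## 2. The symmetric group and factorization functions

A *factorization function* on $\mathcal M_n$ depends only on the degrees and multiplicities of the prime factors. On squarefree polynomials it is given by a class function $\sum_{\lambda\vdash n}\hat a_\lambda X^\lambda$ of $\mathfrak S_n$. Here $X^\lambda$ is the irreducible character, of degree $\dim\lambda$.

Define $F_\lambda$ in terms of Schur functions by
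$$\sum_{\lambda\vdash\deg f}F_\lambda(f)s_\lambda(x)=\prod_{P^r\| f}s_{(r)}(x_1^{\deg P},x_2^{\deg P},\dots).\tag{2.1}$$
Expanding in power sums gives the equivalent formula
$$F_\lambda(f)=\frac1{n!}\sum_{\sigma}X^\lambda(\sigma)\,\#\Big\{x\in\overline{\mathbb F}_q^{\,n}:\ \prod_i(T-x_i)=f,\ x_i^q=x_{\sigma(i)}\Big\}.\tag{2.2}$$
These are the extensions of $X^\lambda$ used in [Sa1]. Following [HM], we say that $a$ is of *von Mangoldt type* if $a=\sum\hat a_\lambda F_\lambda$ on all of $\mathcal M_n$. Since $F_{(n)}=1$, such a function is bounded by the maximum modulus of its class function.

The *rank* of $\lambda$ is the side of the largest square in its diagram. We say $a$ has rank at most $k$ if this holds for every $\lambda$ with $\hat a_\lambda\ne0$. Rank is subadditive under products of Schur functions, by Weyl's inequalities. The functions $\mu,\Lambda,\Lambda_j$ are of von Mangoldt type and rank $1$. The divisor function $d_k$, and any convolution of $k$ of the preceding functions, is of von Mangoldt type and rank at most $k$.

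## 3. A statement of main results

### 3.1.

In this section $C$ is a sufficiently large absolute constant and all implied constants are absolute. We assume that **$q$ is odd and $0\le h\le n-C$.**

**Theorem 3.1.** *Let $a$ be of von Mangoldt type and rank at most $k$, and suppose $q^m\ge(2k)^{Cn}$. Then*
$$V_h(a)=H\Big(1+O\Big(\frac{k^4}q\Big)\Big)\sum_{\lambda_1\le N}|\hat a_\lambda|^2.\tag{3.1}$$
*Moreover, with $v=\sum_{\lambda_1\le N}\hat a_\lambda F_\lambda$,*
$$V_h(a)=\frac H{q^n}\sum_{f\in\mathcal M_n}|v(f)|^2+O\Big(H\sum_{\lambda_1\le N}|\hat a_\lambda|^2q^{-(m-\lambda_1)/200}\Big).\tag{3.2}$$

For $m\ge\varepsilon n$ the hypothesis holds whenever $q\ge(2k)^{C/\varepsilon}$, so $q$ may be fixed. Formula (3.2) then says that only the diagonal terms of $v$ contribute, apart from partitions with $\lambda_1$ near $N$. For this class of functions it answers the question about fixed $q$ raised at the end of [Ro].

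**Theorem 3.2.** *Let $a$ be any factorization function with $|a|\le1$, and suppose $q^m\ge n^{Cn}$. Then*
$$V_h(a)=H\Big(\sum_{\lambda_1\le N}|\hat a_\lambda|^2+O(nq^{-1/2})\Big).$$

Both results come from the next one, which assumes no relation between $q$ and $n$.

**Theorem 3.3.** *For $a$ of von Mangoldt type,*
$$\frac{V_h(a)}H=\sum_{0\le j\le m/100}\frac{\mathcal Q_j(a)}{q^j}+O\bigg(C^nq^{-m/100}\Big(\sum_{\lambda_1\le N}|\hat a_\lambda|\dim\lambda\Big)^2\bigg).$$
*The Hermitian forms $\mathcal Q_j$ are independent of $q$ and are given by (10.1). In particular $\mathcal Q_0(a)=\sum_{\lambda_1\le N}|\hat a_\lambda|^2$.*

As an example, we obtain the fixed-$q$ analogue of the asymptotic that Rodgers proposed for the number $\omega$ of prime factors [Ro, §9].

**Corollary 3.4.** *Fix $0<\delta<1$ and an odd $q\ge q_0(\delta)$. As $n\to\infty$ with $h/n\to\delta$,*
$$V_h(\omega)\sim H\iint_{\delta\le x\le y\le1,\ x+y\ge1}\Big(\frac1x-\frac1y\Big)^2dx\,dy.$$

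### 3.2.

Some lower bound on $q^m$ is necessary in Theorem 3.1. For fixed $q$ and $m$, infinitely many $n$ make all the matrices $\Theta_\chi^n$ of section 4 close to the identity. Then $V_h(\Lambda)\ge HN^2/2$, against a main term of $HN$.

We do not treat even $q$, or functions of unbounded rank over a fixed field. The exponent $1/100$ is also far from the $1/2$ suggested by square-root cancellation.

## 4. Background on Dirichlet characters and sheaves

### 4.1.

Put $u=1/T$ and $G_m=(1+u\mathbb F_q[[u]])/(1+u^{m+1}\mathbb F_q[[u]])$. Short intervals are the fibres of $f\mapsto u^{\deg f}f\in G_m$, and we evaluate characters of $G_m$ on polynomials through this map. Plancherel's formula gives
$$V_h(a)=Hq^{-m}\sum_{\chi\ne1}|\phi_a(\chi)|^2,\qquad \phi_a(\chi)=q^{-n/2}\sum_{f\in\mathcal M_n}a(f)\chi(f).\tag{4.1}$$
The *level* of $\chi$ is the least $l$ such that $\chi$ factors through $G_l$. For $l\ge1$, Weil's theorem gives $\sum_f\chi(f)x^{\deg f}=\det(1-q^{1/2}x\Theta_\chi)$ with $\Theta_\chi\in U(l-1)$. Write $S_\lambda=s_{\lambda'}$. By (2.1) and the dual Cauchy identity,
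$$\phi_{F_\lambda}(\chi)=(-1)^{|\lambda|}S_\lambda(\Theta_\chi).\tag{4.2}$$
This vanishes if $\lambda_1\ge l$. Similarly $\phi_{F_\lambda}(1)=0$ unless $\lambda=(n)$.

### 4.2.

Let $B_m=\mathbb A^m_{\mathbb F_p}$ have coordinates $w_1,\dots,w_m$. For $i=p^si_0$ with $p\nmid i_0$, take the Artin–Schreier–Witt sheaf attached to the vector $(w_iT^{i_0},0,\dots,0)$ of length $s+1$ and a faithful character of $\mathbb Z/p^{s+1}$. Let $\mathcal L$ be the tensor product of these sheaves on $\mathbb A^1\times B_m$. Class field theory identifies the sheaves $\mathcal L_w$, $w\in B_m(\mathbb F_q)$, with the characters of $G_m$ (cf. [Ka1]). The level is the Swan conductor at infinity, which is the largest $l$ with $w_l\ne0$.

Let $A_l\subset B_l$ be defined by $w_i=0$ for all $p\mid i$. There $\mathcal L=\mathcal L_\psi(\sum w_iT^i)$, so we regard points of $A_l$ as polynomials. Put $d(l)=\dim A_l$. Let $A_l^\circ$ (for $p\nmid l$) and $B_l^\circ$ be the loci $w_l\ne0$.

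We ignore universal homeomorphisms. Over a perfect ring $R$, the polar part of a Witt vector over $R((u))$ reduces modulo $F-1$ to a unique sum of vectors of the above shape. Hence a change of coordinate $u\mapsto\tilde u$ at $u=0$ induces an automorphism $w\mapsto\tilde w$ of $B_m$ with
$$\mathcal L_w(u)\cong\mathcal L_{\tilde w}(\tilde u),\tag{4.3}$$
up to a factor that is lisse at $u=0$ and trivial for $w=0$. This automorphism is additive and preserves each $A_l$ and $B_l$.

### 4.3.

We use $\overline{\mathbb Q}_\ell$-sheaves over $\overline{\mathbb F}_p$, in a derived category with functorial fibres. The letter $\jmath$ denotes an open immersion. A complex $K$ on a smooth variety $X$ has *full depth* if $K[\dim X]\in{}^pD^{\ge0}$. We need three standard facts.

**(F1)** [BBD, §4.1] Lisse sheaves have full depth. Full depth is preserved by summands, fibres of morphisms, smooth pullback, restriction to smooth subvarieties, $R\jmath_*$, and $Rf_![r]$ for $f$ smooth and affine of relative dimension $r$. If $K$ has full depth and $i$ is the inclusion of a subvariety of codimension $g$, then $i^!K$ lies in degrees $\ge g$.

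**(F2)** [Sp] If $K$ is equivariant for a linear $\mathbb G_m$-action with positive weights on an affine space, then $R\Gamma(K)$ is the stalk $K_0$.

**(F3)** Nearby cycles $R\Psi$ at $\sigma=0$ commute with external products over the $\sigma$-line [Il1, 4.7]. They vanish on $\mathcal L_\psi(y/\sigma^D)$ [La2, 1.3.1.2]. If $M$ is a complex on an affine space with $M_0=0$, and $\delta(y,\sigma)=(\sigma^{n_i}y_i)_i$ with all $n_i>0$, then $R\Psi(\delta^*M)_0=0$.

For $n_i=1$ the last assertion is Verdier's theorem [Ve, §8, (SP5)]. The general case follows by pulling back along the finite map $y_i\mapsto y_i^{n_i}$.

## 5. Background on symmetric function theory

By Koike [Ko], the irreducible characters of $U(M)$ are
$$S_{\alpha\beta}=\sum_\gamma(-1)^{|\gamma|}S_{\alpha/\gamma}\overline{S_{\beta/\gamma'}},\qquad \alpha_1+\beta_1\le M,\tag{5.1}$$
and for large $M$ the multiplicity of $S_{\alpha\beta}$ in $S_\lambda\overline{S_\nu}$ is $\langle s_{\lambda/\alpha},s_{\nu/\beta}\rangle$. The character $S_{\alpha\beta}$ is the highest constituent of $S_\alpha\overline{S_\beta}$. Subtracting the median entry $t$ of the highest weight shows that every irreducible character has the form
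$$\det{}^t\cdot S_{\alpha\beta}\quad\text{with}\quad\alpha_1,\beta_1\le M/2.\tag{5.2}$$

For $\lambda,\nu\vdash n$ put $\Delta_{\lambda\nu}=q^{-n}\sum_{f\in\mathcal M_n}F_\lambda(f)F_\nu(f)$. Define $c_{\alpha\beta}$ by
$$\mathcal C(x,y)=\prod_{i,j}(1-x_iy_j)\prod_P\sum_{r\ge0}\frac{s_{(r)}(x^{\deg P})s_{(r)}(y^{\deg P})}{q^{r\deg P}}=\sum_{|\alpha|=|\beta|}c_{\alpha\beta}s_\alpha(x)s_\beta(y).$$
The Cauchy identities give
$$c_{\alpha\beta}=\sum_\gamma(-1)^{|\gamma|}\Delta_{\alpha/\gamma,\beta/\gamma'},\qquad \Delta_{\lambda\nu}=\sum_{\alpha,\beta}c_{\alpha\beta}\langle s_{\lambda/\alpha},s_{\nu/\beta}\rangle.\tag{5.3}$$
Finally put $I^M_{\alpha\beta}(\lambda,\nu)=\int_{U(M)}S_\lambda\overline{S_\nu S_{\alpha\beta}}$.

**Lemma 5.1.** *Let $\alpha,\beta\vdash r$ and $M\ge2r$.*

*(a) $c_{\alpha\beta}$ is a polynomial in $1/q$ vanishing to order at least $r/2$. Its coefficients have absolute sum $O(3^r\dim\alpha\dim\beta)$.*

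*(b) On partitions of rank at most $k$, the matrix $I^M_{\alpha\beta}$ has operator norm at most $(4k+1)^{2r}/(\dim\alpha\dim\beta)$.*

*(c) If $\min(\lambda_1,\nu_1)+r\le M$, then $I^M_{\alpha\beta}(\lambda,\nu)=\langle s_{\lambda/\alpha},s_{\nu/\beta}\rangle$.*

*Proof.* (a) Expand $\log\mathcal C$ in power sums and $1/q$. There are $d^{-1}\sum_{s\mid d}\mu(s)q^{d/s}$ primes of degree $d$. The leading parts of the linear terms cancel $\log\prod(1-x_iy_j)$, and each remaining term of degree $r$ in $x$ has order at least $r/2$ in $1/q$. Weighted by $3^{-r}$, the coefficients of $\log\mathcal C$ are absolutely summable, hence so are those of $\mathcal C$. Pass to Schur functions using $|X^\alpha|\le\dim\alpha$.

(b) A highest weight in a tensor product is the highest weight of one factor plus a weight of the other. So an entry vanishes unless $\alpha\subset\lambda$ and $\beta\subset\nu$, and we may assume $\alpha,\beta$ have rank at most $k$. Now
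$$0\le I^M_{\alpha\beta}(\lambda,\nu)\le\langle s_\lambda s_\beta,s_\nu s_\alpha\rangle,$$
and only partitions of rank at most $2k$ occur in these products. On such partitions, multiplication by $p_1$ is a $0$–$1$ matrix with at most $4k+1$ nonzero entries in each row and column. Multiplication by $s_\beta$ is dominated entrywise by multiplication by $p_1^r/\dim\beta$, and likewise for $\alpha$.

(c) Insert (5.1). Under the hypothesis each resulting integral is a Hall inner product, so it is unchanged as $M$ increases. ∎

## 6. The zeros that disappear when the level drops

### 6.1.

We shall compare our family with one that has a second pole. Let $e$ be zero or a positive integer prime to $p$. If $e>0$, let $Z\cong\mathbb A^e$ be the space of monic polynomials $P_-(u)$ of degree $e$. If $e=0$, let $Z$ be a point and $P_-=0$.

Take $\mathcal L\otimes\mathcal L_\psi(P_-)$ on $\mathbb G_m\times B_m\times Z$. Extend it by zero to $u=0$ and by $R\jmath_*$ to $T=0$. Its cohomology along $\mathbb P^1$ is a single sheaf $L$ on $B_m\times Z$, in degree $1$. The dual rank one sheaf gives $L'$ in the same way.

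Near $T=0$ the family is étale locally constant: for $e>0$, use the coordinate $P_-^{-1/e}$. So the formation of $L$ commutes with base change, and the family is locally acyclic away from $u=0$. By [La1], $L$ is lisse of rank $l+e$ on $B_l^\circ\times Z$ for $l\ge1$. The Künneth formula and (F1) show that
$$\text{every tensor product of copies of $L$ and $L'$ has full depth on every }A_l\times Z.\tag{6.1}$$

Put $L_c=L$ if $e>0$, and $L_c=H^1_c(\mathbb A^1,\mathcal L)$ if $e=0$. In the latter case $L/L_c=\overline{\mathbb Q}_\ell(-1)$ where $w\ne0$, and $L$ vanishes at $w=0$. In both cases cup product pairs $L_c$ and $L'_c$ perfectly at every point with $w\ne0$.

**Lemma 6.1.** *Let $\Sigma=A_l^\circ\times Z$ with $l\ge1$. On the henselization of $B_m\times Z$ along $\Sigma$ there are canonical splittings $L=L_{\rm in}\oplus E$ and $L'=L'_{\rm in}\oplus E'$. The first summands are lisse. The second vanish on $\Sigma$, are pointwise dual, and depend only on the germ of the rank one sheaf along $\{u=0\}\times\Sigma$.*

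*Proof.* The lisse sheaf $L|_\Sigma$ extends to a lisse sheaf $L_{\rm in}$ mapping to $L$, and similarly for $L_c$ and $L'_c$. The pairing between $L_{c,\rm in}$ and $L'_{c,\rm in}$ is perfect. Hence the orthogonal complement $E\subset L_c$ of $L'_{c,\rm in}$ is a complement to $L_{\rm in}$.

At a geometric point $\xi$ of $\Sigma$, proper base change identifies $L/L_{\rm in}$ with the vanishing cycles over the base $B_m\times Z$ [Il2, §1]. These are supported at $u=0$, and are computed on the strict henselization at $(u=0,\xi)$, compatibly with specialization of $\xi$. ∎

By its definition, the summand $E$ for a stratum is contained in the summand $E$ for any deeper stratum.

A *construction* will mean a composite of the following operations:

- $i_*i^*$, $i_*i^!$, $\jmath_!\jmath^*$ or $R\jmath_*\jmath^*$, for one of the subvarieties $A_l,B_l$ and its complement;
- passage to a cohomology sheaf;
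- twisting on a stratum by a Kummer sheaf $\kappa(w_l)$ of finite order.

Constructions commute with smooth pullback and with tensoring by lisse sheaves.

**Lemma 6.2.** *Apply a construction to a tensor product of Schur functors of $E$ and $E'$, and restrict to $\Sigma$. The resulting cohomology sheaves are direct sums of Kummer sheaves in $w_l$.*

*Proof.* Let $\Sigma'\to\Sigma$ adjoin a sufficiently divisible root of $w_l$, of order prime to $p$. A point of $\Sigma'$ gives a Laurent polynomial $P=\sum w_iT^i+P_-$ and a coordinate $\tilde u=P^{-1/l}$. Consider the smooth maps
$$\Sigma'\times B_m\to B_m\times Z,\ \ (P,w)\mapsto P+w,\qquad\quad \Sigma'\times B_m\to B_m,\ \ (P,w)\mapsto T^l+\tilde w.$$
By (4.3), near $u=0$, $w=0$ they give the same rank one sheaf, the same subvarieties and the same Kummer twists. By Lemma 6.1 they give the same result on $\Sigma'\times\{0\}$. The second map is constant there. So our sheaves are trivialized by $\Sigma'$. ∎

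### 6.2.

Call $l$ *good* if $p\nmid l(l-1)$.

**Lemma 6.3.** *Let $l$ be good. On $A_l^\circ\times Z$, a sheaf $\kappa\otimes(\det L)^t$ is either constant or ramified along $A_{l-1}\times Z$. Near a point of $A_{l'}^\circ\times Z$ with $1\le l'\le l-5$, the Zariski closure $G$ of the local monodromy of $E$ on $A_l^\circ\times Z$ contains $SL(E)$.*

*Proof.* The sheaf $\det L$ has finite order [De, 1.3.4] and traces in $\mathbb Q(\zeta_p)$, so its order divides $2p$. Thus $(\det L)^p$ is a Kummer sheaf. By Lemma 6.1, inertia along the divisor acts by $\operatorname{diag}(1,\dots,1,\det L)$, and this character is independent of $e$.

On the transversal line $yT^l+T^{l-1}$, rescaling $T$ gives $y^{1-l}(T^l+T^{l-1})$. The polynomial $T^l+T^{l-1}$ is tamely ramified and has exactly one nonzero critical value. By stationary phase [La2, §2], $\det L$ is wildly ramified at $y=0$. So inertia acts through a pseudo-reflection $\gamma$ of order $p$ or $2p$. If $\kappa\otimes(\det L)^t$ is unramified, then $p\mid t$, so it is an unramified Kummer sheaf and is constant.

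By purity of the branch locus, the conjugates of $\gamma$ generate a dense subgroup of $G$. For $e=0$, the sheaf $L_c$ comes from the Fourier transform of the constant sheaf on the curve $T\mapsto(T^i)_{i\le l,\,p\nmid i}$. That transform is a simple perverse sheaf, so $L_c=\jmath_*\jmath^*L_c$ on $A_l\setminus\{0\}$. Hence $E$ and its dual have no $G$-invariants. A $G$-stable subspace is either fixed pointwise by $\gamma$ or contains the image of $\gamma-1$. It follows that $E$ is irreducible.

A pseudo-reflection of order at least $3$ cannot permute the summands of a direct sum nontrivially, so $G$ is primitive. Nor is it a tensor product of two matrices of size at least $2$. By Clifford theory, $G^0$ is therefore scalar or irreducible. In the first case $G$ is finite, but a finite primitive reflection group with reflections of order at least $3$ has dimension at most $4$ [ST]. In the second case we use [Ka2, Thm. 1.5]: an irreducible semisimple Lie algebra normalized by a pseudo-reflection of determinant $\ne\pm1$ is $\mathfrak{sl}(E)$. ∎

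Let $\mathbb S_\lambda$ be the Schur functor with character $S_\lambda$. On a stratum we write
$$W=\kappa\otimes(\det L)^t\otimes\mathbb S_\lambda L\otimes\mathbb S_\nu L'.\tag{6.2}$$

**Lemma 6.4.** *Let $l$ be good, let $W$ live on $A_l^\circ\times Z$, and let $\jmath_*W$ be its underived direct image on $A_l\times Z$. Put $\mathcal N=\bigoplus_\gamma\mathbb S_{\lambda/\gamma}L\otimes\mathbb S_{\nu/\gamma}L'$ if $\kappa\otimes(\det L)^t$ is constant, and $\mathcal N=0$ otherwise.*

*(a) There is a natural map $\mathcal N\to\jmath_*W$. It is an isomorphism at points of level $l'\ge1$ with $l-l'>\max(\lambda_1,\nu_1,4)$.*

*(b) Along a stratum of positive level and codimension $g\ge1$, the complex $i^!\jmath_*W$ lies in degrees $\ge\max(2,g/2-5)$.*

*Proof.* (a) Decompose $W$ using Lemma 6.1. Since $\dim E>\lambda_1,\nu_1$, a factor $\mathbb S_\gamma E\otimes\mathbb S_\eta E'$ has $SL(E)$-invariants only if $\gamma=\eta$. They then form a line fixed by $GL(E)$. By Lemma 6.3, $\jmath_*W$ and $\mathcal N$ have isomorphic stalks.

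Let $\delta\in L_c\otimes L'_c$ be the tensor dual to cup product on $A_l^\circ\times Z$. Its powers give sections of $\mathbb S_\gamma L\otimes\mathbb S_\gamma L'$, and multiplication by these defines the map. Locally $\delta=\delta_{\rm in}+\delta_E$. So the map on stalks is triangular with respect to $|\gamma|$, with invertible diagonal.

(b) The bound $2$ holds because $i^!R\jmath_*=0$. For the other bound assume $g>10$, and work on a strict henselization at a point of the stratum. Let $R$ be the generic rank of $E$. By (5.2) it suffices to treat $\kappa\otimes(\det E)^{t'}\otimes\mathbb S_\alpha E\otimes\mathbb S_\beta E'$ with $\alpha_1,\beta_1\le R/2$.

Let $g_1$ be the least codimension at which the level has dropped by more than $\max(R/2,4)$. Among $x$ consecutive integers, the number prime to $p$ is within $1$ of $(1-1/p)x$. Hence $g_1\le g/2+5$.

The proof of (a) applies to $E$ and $E'$. On the closed stratum of codimension $g_1$ it identifies our direct image with a sum of sheaves $\mathbb S_{\alpha/\gamma}E\otimes\mathbb S_{\beta/\gamma}E'$, which have full depth by (6.1). The rest of the direct image is filtered by extensions by zero of lisse sheaves on strata of smaller codimension. Each of these has full depth on the closure of its stratum. So (F1) gives degrees $\ge g-g_1$. ∎

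## 7. A Lefschetz theorem

**Proposition 7.1.** *Let $W$ be as in (6.2).*

*(a) If $W$ lives on $B_m^\circ\times Z$, the fibre of $R\Gamma(B_m\times Z,R\jmath_*W)\to R\Gamma(A_m\times Z,R\jmath_*W)$ lies in degrees $\ge d(m)$.*

*(b) If $W$ lives on $A_l^\circ\times Z$, then $R\Gamma(A_l\times Z,\jmath_!W)$ lies in degrees $\ge d(l)-1$.*

*(c) Unless $\lambda=\nu=\emptyset$, the complex $R\Gamma(A_l\times Z,\mathbb S_\lambda L\otimes\mathbb S_\nu L')$ lies in degrees $\ge d(l)$.*

*Proof.* For $e=0$, scaling $T$ contracts $B_m$, and all three complexes vanish by (F2). Let $e>0$, and take $m=l$ in (b) and (c).

***Step 1:*** Passing to summands, we may replace the Schur functors and the determinant by a tensor product of $r$ copies of $L$ or $L'$. Let $X=\mathbb A^r\times B_m$ in case (a), and $X=\mathbb A^r\times A_m$ otherwise.

Extend $\bigotimes_i\mathcal L_w(u_i)^{\pm1}$ by zero across each $u_i=0$, and apply the construction in the statement. This gives a complex $K$ of full depth on $X$. In the three cases put
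$$X_0=\mathbb A^r\times A_m,\quad \mathbb A^r\times A_{m-1},\quad\{u_1=0\},\qquad\quad d'=d(m),\quad d(m)-1,\quad d(m).$$
Twist $K$ by $\mathcal L_\psi(\sum\pm P_-(u_i))$. By the Künneth formula and local constancy near $T=0$, it suffices to show that restriction of cohomology from $X\times Z$ to $X_0\times Z$ has fibre in degrees $\ge r+d'$.

***Step 2:*** We turn this fibre into a stalk. Let $\mathcal P=A_m\times Z$, viewed as a space of Laurent polynomials
$$P=P_++P_-=u^e+\sum_{-e<i\le m}b_iT^i.$$
Let $D$ be prime to $p$ and sufficiently divisible, and put $s=\sigma^{eD}$. Set $\mathcal X=X\times\mathcal P\times\mathbb A^1_\sigma$ and $\mathcal X_0=X_0\times\mathcal P\times\mathbb A^1_\sigma$, also imposing $b_m=0$ on $\mathcal X_0$ in case (b).

On $\sigma\ne0$, let $\mathcal K$ be the pullback of $K$ by $(u,w+P_+/s)$, twisted by $\mathcal L_\psi(\sum\pm P_-(u_i)/s)$. It is equivariant when $u_i$, $b_i$, $w_{p^ji_0}$, $\sigma$ are given the positive weights $D$, $(i+e)D$, $i_0D$, $1$. With $\jmath$ now the inclusion of $\sigma\ne0$, let
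$$\mathcal R=\operatorname{fibre}\big((R\jmath_*\mathcal K)|_{\mathcal X_0}\to R\jmath_*(\mathcal K|_{\mathcal X_0})\big).$$
The slices $\sigma=1$ are affine space bundles over $X\times Z$ and $X_0\times Z$. By (F2), the stalk $\mathcal R_0$ is therefore the fibre from Step 1 tensored with $H^*(\mathbb G_m)$.

By (F1), $\mathcal R$ has full depth on $\mathcal X_0$. It thus suffices to show that $\mathcal R$ is supported on the locus
$$\sigma=0,\qquad P_+=0,\qquad\text{each }u_i\text{ is zero or a critical point of }P,\tag{7.1}$$
which has codimension at least $r+d'$.

Let $K'$ be the extension by zero of $K|_{X\setminus X_0}$, and form $\mathcal K'$ from it as above. Then $\mathcal R=(R\jmath_*\mathcal K')|_{\mathcal X_0}$, and this vanishes for $\sigma\ne0$.

Consider a point $(u^0,w^0,P^0,0)$ of $\mathcal X_0$. If some $u_i^0\ne0$ is not critical, use $P(u_i)$ as a coordinate in place of $u_i$. The stalk then vanishes by the first two assertions of (F3). It remains to treat the case where $P^0_+$ has degree $l'\ge1$, necessarily prime to $p$. The substitution $(w,P)\mapsto(w-w^0,P+sw^0)$ lets us assume $w^0=0$.

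***Step 3:*** We separate the variables. Since $\mathcal L_\psi(b^pT^{pi}/s)\cong\mathcal L_\psi(s^{1-1/p}bT^i/s)$, allowing every $b_i$ with $-e<i\le m$ to vary only multiplies $\mathcal X$ by an affine space. We do so.

Stalks of $R\jmath_*$ are unchanged by completion. Work over the completed local ring of $\mathcal P$ at $P^0$, with the ideal $\mathfrak a=(b_{l'+1},\dots,b_m)$. Successive approximation modulo powers of $\mathfrak a$ gives two normal forms.

First, there is a coordinate $\tilde u$ at $u=0$ with
$$P=\tilde u^{-l'}+\sum_{l'<i\le m}\beta_i\tilde u^{-i},\qquad\beta_i\in\mathfrak a.$$
Indeed, errors with a pole of order at most $l'$ are absorbed into $\tilde u$ because $p\nmid l'$, and the others into $\beta$. Modulo $\mathfrak a^2$, the $\beta_i$ are an invertible triangular transform of $b_{l'+1},\dots,b_m$.

Second, there is a Laurent polynomial $\tilde P\equiv P\pmod{\mathfrak a}$ of the same shape and of degree $l'$, and a coordinate $\tilde u\equiv u\pmod{\mathfrak a}$ at each nonzero $u_i^0$, such that $P(u)=\tilde P(\tilde u)$. Here errors divisible by $dP/du$ are absorbed into $\tilde u$. The others are absorbed into $\tilde P$ by Nakayama's lemma, because the $e+l'$ consecutive monomials $T^i$, $-e<i\le l'$, span $\overline{\mathbb F}_p[u^{\pm1}]/(dP^0/du)$.

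***Step 4:*** Let $\mathcal I=\{i:u_i^0=0\}$, and define $\tilde w$ by (4.3). Together with $\sigma$, the two groups
$$\big((\tilde u_i)_{i\in\mathcal I},\ \beta,\ \tilde w\big),\qquad\big((\tilde u_i)_{i\notin\mathcal I},\ \tilde P\big)$$
form a system of formal coordinates. For $i\notin\mathcal I$ the factor $\mathcal L_w(u_i)$ is lisse, hence constant. So $\mathcal K'$ is an external product over the $\sigma$-line, with second factor $\mathcal L_\psi(\sum_{i\notin\mathcal I}\pm\tilde P(\tilde u_i)/s)$.

Let $K'_{\mathcal I}$ be the analogue of $K'$ in the variables indexed by $\mathcal I$. Let $M$ be its pullback by $(u,\beta,w)\mapsto(u,\,T^{l'}+\sum\beta_iT^i+w)$. With $\tau=s^{1/l'}$, the first factor is the pullback of $M$ by the dilation
$$\tilde u_i\mapsto\tau\tilde u_i,\qquad\beta_i\mapsto\tau^{i-l'}\beta_i,\qquad\tilde w_{p^ji_0}\mapsto\tau^{i_0}\tilde w_{p^ji_0}.$$
Since $K'$ vanishes on $X_0$, we have $M_0=0$. By (F3) the nearby cycles vanish at our point, and hence so does $\mathcal R$. This proves (7.1). ∎

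## 8. Schur functions of zeros

### 8.1.

From now on $m$ is large. Let $U$ be the strict henselization of $B_m\times Z$ at the point $w=(1,0,\dots,0)$, with $P_-=u^e$ if $e>0$. Let $E_U,E'_U$ be the summands from Lemma 6.1 there. For $W$ as in (6.2), projection gives a map
$$W|_U\to W_U:=\kappa\otimes(\det L)^t\otimes\mathbb S_\lambda E_U\otimes\mathbb S_\nu E'_U.$$

**Proposition 8.1.** *Let $\lambda_1,\nu_1\le m/2$, and let $U^\circ$ be the part of $U$ of level $m$. Then $H^i(B_m^\circ\times Z,W)\to H^i(U^\circ,W_U)$ is an isomorphism for $i<m/45-2$.*

*Proof.* A construction applied to $W$ and $W_U$ gives a map $K|_U\to K_U$. Let $\mathsf F(K)$ be the fibre of $R\Gamma(B_m\times Z,K)\to R\Gamma(U,K_U)$.

Index the strata $A_l^\circ\times Z$ by $d=d(l)$, and let stratum $0$ be $\{0\}\times Z$. Let $\rho_d\ge0$ be the least degree in which $\mathsf F(R\jmath_*W)$ has cohomology, over all $W$ on stratum $d$ with $\lambda_1,\nu_1\le m/2$. Put $\rho_0=0$.

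By Lemmas 6.1 and 6.2, on any stratum of positive level the cohomology sheaves of $i^*K$ and $i^!K$ are direct sums of such sheaves $W$. The same decomposition holds for $K_U$, compatibly with the projections, since the summand $E$ of that stratum lies in $E_U$. Filtering by supports, we conclude that if $i^!K$ lies in degrees $\ge c$ on stratum $d$, then that stratum contributes to $\mathsf F(K)$ only in degrees $\ge\rho_d+c$.

Apply this to $\jmath_!W$ on stratum $d\ge2$. Its counterpart on $U$ has zero stalk at the closed point. Proposition 7.1(b) and (F1) give
$$\rho_d\ge\min_{1\le g\le d}(\rho_{d-g}+g-1).\tag{8.1}$$

This gains nothing when $g=1$, so we also use $\jmath_*W$. Put $d_0=\lceil(1-1/p)m/2\rceil+2$. Across $d_0$ strata the level drops by more than $m/2$. Suppose $d>d_0$ and stratum $d$ has good level.

By Lemma 6.4(a) there is a sheaf $\mathcal A$ that equals $\jmath_*W$ away from stratum $0$, and equals $\mathcal N$ on the closure of stratum $d-d_0$. It is filtered by that restriction of $\mathcal N$ and by extensions by zero from the higher strata. This is compatible with projection on $U$, which sends $\delta$ to $\delta_{E_U}$.

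By Proposition 7.1(b) and (c), $\mathsf F(\mathcal A)$ lies in degrees $\ge d-d_0$. Here a constant summand of $\mathcal N$ has $\mathsf F=0$, and the other summands have counterparts with zero stalk at the closed point of $U$. By (F1) and (6.1), $i^!\mathcal A$ lies in degrees $\ge d-d_0$ on stratum $0$. With Lemma 6.4(b) we obtain
$$\rho_d\ge\min\Big(d-d_0-1,\ \min_{1\le g<d}\big(\rho_{d-g}+\max(1,g/2-6)\big)\Big).\tag{8.2}$$

We have $\max(1,g/2-6)\ge(g+1)/15$. Also, since $p$ is odd, if stratum $d\ge2$ is not good then stratum $d-1$ is good. Induction using (8.1) and (8.2) now gives
$$\rho_d\ge\frac{d-d_0-2}{15}\ \text{ for all }d,\qquad \rho_d\ge\frac{d-d_0-1}{15}\ \text{ for good strata}.$$

Finally let $K=R\jmath_*W$ with $W$ on $B_m^\circ\times Z$. Its restriction to $A_m\times Z$ has full depth. By Proposition 7.1(a), $\mathsf F(K)$ lies in degrees at least
$$\min_{0\le g\le d(m)}(\rho_{d(m)-g}+g)\ge\frac{d(m)-d_0-2}{15}\ge\frac m{45}-\frac13.\qquad∎$$

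### 8.2.

**Theorem 8.2.** *Fix $p$, $m$ and an irreducible character $S_{\alpha\beta}$ of $U(N)$ with $|\alpha|=|\beta|$. As $q\to\infty$ through powers of $p$, the average of $S_{\alpha\beta}(\Theta_\chi)$ over characters of level $m$ is $c_{\alpha\beta}+O(q^{1-m/90})$.*

The implied constants in this subsection may depend on everything except $q$.

*Proof.* Let $\chi'$ be the character of $\mathcal L_\psi(P_-)$, and let $\Theta_{\chi\chi'}$ be the unitarized Frobenius on $L_c$. Put $\Phi_\lambda=q^{-|\lambda|/2}\sum_{T\nmid f}F_\lambda(f)\chi\chi'(f)$. For $\lambda_1,\nu_1\le m/2$ consider
$$M_e=q^{-m-e}\sum_{\chi\text{ of level }m}\ \sum_{P_-\in Z(\mathbb F_q)}(\det\Theta_{\chi\chi'})^t\,\Phi_\lambda\overline{\Phi_\nu}.$$

Twist $L$ and $L'$ by $1/2$, and normalize the determinant to weight $0$. Then $H^i(B_m^\circ\times Z,W)$ has weights $\ge i$ [De]. By the trace formula and Poincaré duality, $(-1)^{|\lambda|+|\nu|}\overline{M_e}$ is the alternating trace of inverse Frobenius on these groups.

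By Lemma 6.1, $H^i(U^\circ,W_U)$ is independent of $e$, up to the constant twist $(\det L_{\rm in})^t$. The map in Proposition 8.1 commutes with Frobenius. Hence
$$M_0=\zeta M_e+O(q^{1-m/90}),\qquad|\zeta|=1,\quad\zeta=1\text{ if }t=0.\tag{8.3}$$

We evaluate $M_e$ for $e>|\lambda|+|\nu|$. If $p\nmid t$, choose $e$ so that $p$ divides neither $e$ nor $t(m+e)+|\lambda|-|\nu|$. Summing over the constant term of $P_-$ then gives $M_e=0$.

Suppose $p\mid t$. The product formula for root numbers gives $\det\Theta_{\chi\chi'}=\det\Theta_\chi\det\Theta_{\chi'}$, up to a fixed sign and a $p$-th root of unity. As in Lemma 6.3, the determinant of the family $\chi'$ has order dividing $2p$, so its $p$-th power is constant on the affine space $Z$. Thus $(\det\Theta_{\chi\chi'})^t$ does not depend on $P_-$.

Summing over $P_-$ now leaves only the pairs $(f,g)$ whose inverse roots have equal power sums of orders $0,\dots,e-1$. By the Vandermonde determinant, these are the pairs $f=f_0f_1^p$, $g=f_0g_1^p$ with $f_1,g_1$ coprime. Those with $\deg f_1g_1=j$ contribute
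$$O(q^{-(p/2-1)j})=O(q^{-pj/6}).$$
Here $pj\ge\big||\lambda|-|\nu|\big|$. If $t=0$ and $f\ne g$, the sum over $\chi$ vanishes unless $f_1^p$ and $g_1^p$ agree in $G_{m-1}$, which forces $pj\ge m$.

Restore the prime $T$ by $\phi_{F_\lambda}=\sum_\eta q^{-|\lambda/\eta|/2}\Phi_\eta$, where $e=0$ and the sum is over horizontal strips $\lambda/\eta$. By (4.2) and (8.3), the average of $\det^tS_\lambda\overline{S_\nu}$ is
$$\begin{cases}\Delta_{\lambda\nu}+O(q^{1-m/90})&\text{if }t=0\text{ and }|\lambda|=|\nu|,\\ O(q^{1-m/90})&\text{if }t\ne0\text{ and }|\nu|-|\lambda|=tN.\end{cases}$$

Write the given character in the form (5.2) and expand it by (5.1). If its median weight is zero, the theorem follows from (5.3). Otherwise its average is $O(q^{1-m/90})$. In that case $|\alpha|\ge N/2$, so also $c_{\alpha\beta}=O(q^{-N/4})$ by Lemma 5.1(a). ∎

## 9. A bound for the number of eigenvalues

The next lemma makes the constant in Theorem 8.2 irrelevant. For $\lambda,\nu\vdash n$ put
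$$R_{\lambda\nu}(q)=\sum_{f,g\in\mathcal M_n,\ \deg(f-g)\le h}F_\lambda(f)F_\nu(g).$$

**Lemma 9.1.** *We have $R_{\lambda\nu}(p^r)=\sum_i\pm\gamma_i^r$ for all $r\ge1$, with at most $C^n\dim\lambda\dim\nu$ terms.*

*Proof.* Let $G=\mathfrak S_n\times\mathfrak S_n$ act on $z=(x,y,t)\in\mathbb A^{2n+m}$. Let $V$ be its representation indexed by $(\lambda,\nu)$, and put $\Phi(z)=\sum_{j\le m}t_j(e_j(x)-e_j(y))$. By (2.2),
$$q^mR_{\lambda\nu}(q)=\frac1{|G|}\sum_{g\in G}\operatorname{tr}(g|V)\sum_{z^q=gz}\psi(\operatorname{Tr}\Phi(z)).$$
Sort the terms by the coordinates that vanish. This gives at most $(n+1)^22^m$ sums of the same kind over tori of dimension $M\le3n$, with $V$ replaced by a space of invariants in $V$. It suffices to treat one of them. By the trace formula it is a finite signed sum of powers of Frobenius eigenvalues, and these have $p$-adic valuation at most $M$ [SGA7, XXI, §5].

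Let $\theta(x)=\exp(\pi(x-x^p))$ be Dwork's splitting function. Its $i$-th coefficient has valuation at least $bi$, where $b=(p-1)/p^2$. Let $\mathcal E=\prod\theta(\pm z^\mu)$, the product being over the signed monomials of $\Phi$.

Define the weight $|\mu|$ as the maximum of the total degree of $z^\mu$ in $t$ and its degrees in the individual $x_i$ and $y_i$. Every monomial of $\Phi$ has weight $1$. Let $\mathcal B$ be the $p$-adic Banach space with orthonormal basis $p^{b|\mu|}z^\mu$, $\mu\ge0$. Let $\mathsf U$ be multiplication by $\mathcal E$ followed by $\sum c_\mu z^\mu\mapsto\sum c_{p\mu}z^\mu$. It commutes with $G$, and its row indexed by $\mu$ has valuation at least $b(p-1)|\mu|\ge4|\mu|/9$.

At the Teichmüller lift of a solution of $z^q=gz$, the product $\mathcal E(z)\mathcal E(z^p)\cdots\mathcal E(z^{q/p})$ equals $\psi(\operatorname{Tr}\Phi(z))$, as one sees on each $g$-orbit of monomials. The solutions form a group of order $\det(q-g)$, and summing over it selects the monomials $z^{q\mu-g\mu}$. So the inner sum is $\det(q-g)\operatorname{tr}(g\mathsf U^r)$. The whole sum is therefore
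$$\sum_i(-1)^i\operatorname{tr}\big((p^{M-i}\mathsf U)^r\mid(\mathcal B\otimes\wedge^i\mathbb Q^M\otimes V)^G\big).$$

It remains to count the eigenvalues of $\mathsf U$ of valuation at most $M$ on $(\mathcal B\otimes\wedge^*\mathbb Q^M\otimes V)^G$. This space is an orthogonal sum of pieces of weight $j$, of dimension $h_j$ say. By the row estimate, the Newton polygon lies above the polygon with slopes $4j/9$ of multiplicity $h_j$. Hence the count is at most $2\sum_{j\le5M}h_j$.

A permutation with $c$ cycles has trace $(5M+1)^c$ on the monomials in $x$ of weight at most $5M$, and trace at most $2^c$ in modulus on the exterior algebra. Averaging characters over $G$ gives
$$\sum_{j\le5M}h_j\le2^m\binom{5M+m}m\binom{10M+n+1}n^2\dim V\le C^n\dim V.\qquad∎$$

## 10. Proofs of the main theorems

### 10.1.

Let $J=\lfloor m/100\rfloor$. For $j\le J$, define $\mathcal Q_j(a)$ to be the coefficient of $q^{-j}$ in
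$$\Big(1-\frac1q\Big)\sum_{0\le i\le J}q^{-i}\sum_{|\alpha|=|\beta|\le2J}c_{\alpha\beta}\sum_{\lambda_1,\nu_1\le N}\hat a_\lambda\overline{\hat a_\nu}\,I^{N-i}_{\alpha\beta}(\lambda,\nu).\tag{10.1}$$
The value of $\mathcal Q_0$ follows from Schur orthogonality.

*Proof of Theorem 3.3.* By (4.1) and (4.2),
$$\frac{V_h(a)}H=q^{-n}\sum_{\lambda_1,\nu_1\le N}\hat a_\lambda\overline{\hat a_\nu}R_{\lambda\nu}(q),\qquad q^{-n}R_{\lambda\nu}(q)=q^{-m}\sum_{\chi\ne1}S_\lambda\overline{S_\nu}(\Theta_\chi).$$
There are $(1-1/q)q^{m-i}$ characters of level $m-i$. Bound those with $i>J$ trivially. For the others, decompose $S_\lambda\overline{S_\nu}$ into irreducible characters and apply Theorem 8.2 and Lemma 5.1(a).

Since $J+1\le m/90-1$, it follows that $q^{-n}R_{\lambda\nu}(q)$ equals the $(\lambda,\nu)$ entry of $\sum_{j\le J}\mathcal Q_jq^{-j}$, up to $O_{n,p}(q^{-J-1})$. This holds for all powers $q$ of $p$.

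A finite sum $\sum c_i\gamma_i^r$, with distinct $\gamma_i$ and nonzero $c_i$, is $O(\rho^r)$ only if every $|\gamma_i|\le\rho$. Hence the terms in Lemma 9.1 with $|\gamma_i|>p^{n-J-1}$ give exactly the main term. The remaining terms contribute at most $C^n\dim\lambda\dim\nu\,q^{-J-1}$. ∎

*Proof of Theorem 3.1.* Put $\|v\|^2=\sum_{\lambda_1\le N}|\hat a_\lambda|^2$. A diagram of rank at most $k$ has at most $2k$ corners, so $\dim\lambda\le(2k)^n$. By Cauchy–Schwarz and the hypothesis on $q^m$, the error in Theorem 3.3 is $O(q^{-m/200}\|v\|^2)$.

Only terms with $i+|\alpha|/2\le j$ contribute to $\mathcal Q_j$. So Lemma 5.1 bounds the norm of $\mathcal Q_j$, on partitions of rank at most $k$, by $(C_1k)^{4j}\le q^{j/2}$, with $C_1$ absolute. Summing over $j\ge1$ proves (3.1).

Replace $I^{N-i}_{\alpha\beta}$ by its value for large $N$, and remove the truncations at $J$. This gives forms $\mathcal Q_j^\infty$ obeying the same bound. By (5.3),
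$$\sum_{j\ge0}\mathcal Q_j^\infty(a)q^{-j}=q^{-n}\sum_f|v(f)|^2.$$
The terms with $j>J$ contribute $O(q^{-m/200}\|v\|^2)$. By Lemma 5.1(c), $\mathcal Q_j-\mathcal Q_j^\infty$ involves only partitions with $\lambda_1,\nu_1\ge m-2j$. The remaining discrepancy is therefore
$$\ll\sum_jq^{-j/2}\sum_{m-2j\le\lambda_1\le N}|\hat a_\lambda|^2\ll\sum_{\lambda_1\le N}|\hat a_\lambda|^2q^{-(m-\lambda_1)/4}.$$
This proves (3.2). ∎

### 10.2.

*Proof of Theorem 3.2.* Note that $q\ge n^C$. Call $g$ square-full if each of its prime factors is repeated. We may write
$$a(f)=\sum_{g\mid f,\ g\text{ square-full}}a_g(f/g),$$
where $a_g$ is of von Mangoldt type and depends only on the degrees and multiplicities in $g$. Indeed, taking $f=gf_1$ with $f_1$ squarefree and prime to $g$ determines $a_g$ recursively. The function $a_1$ is $\sum\hat a_\lambda F_\lambda$. A polynomial of degree $j$ has at most $j^i$ divisors of degree $j-i$, so induction gives $|a_g|\le(2j)^j$ when $\deg g=j$.

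Use the norm $\|\phi\|^2=q^{-m}\sum_{\chi\ne1}|\phi(\chi)|^2$. Then $\|\phi_{a_g}\|\ll(2j)^j$. This follows from Theorem 3.1 with $k=\lfloor\sqrt n\rfloor$ if $n-j>m$, and from orthogonality otherwise.

There are $O(1)^j$ types of $g$ of degree $j$. For one type write $g=g_2^2g_3$, where $g_2$ is squarefree and prime to $g_3$, and all multiplicities in $g_3$ are at least $3$. There are at most $q^{\deg g_3/3}$ choices of $g_3$.

Since $p$ is odd, $\chi^2\ne1$. Weil's bound shows that the sum of $\chi^2(P)$ over primes $P\nmid g_3$ of degree $d$ is at most $3nq^{d/2}$ in modulus. Expressing elementary symmetric functions through power sums, we get
$$q^{-j/2}\Big|\sum_{g\text{ of this type}}\chi(g)\Big|\le(3n)^{\deg g_2}q^{-\deg g_2/2-\deg g_3/6}.$$
Hence
$$\|\phi_a-\phi_{a_1}\|\ll nq^{-1/2}+\sum_{j\ge4}(C_1n^2q^{-1/6})^j\ll nq^{-1/2}.$$
Applying (3.1) to $a_1$ completes the proof. ∎

## 11. The number of prime factors

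*Proof of Corollary 3.4.* The function $a(f)=\sum_{P^r\mid f}1/r$ is of von Mangoldt type and agrees with $\omega$ on squarefree polynomials.

In $\phi_a-\phi_\omega$, the terms with $\deg P=d$ and a given $r\ge2$ vanish unless $rd>h+1$. Otherwise they have norm $O(nq^{-rd/6})$, by Weil's bound for $r=2$ and trivially for $r\ge3$. So we may replace $\omega$ by $a$.

By [Ro, §9], apart from $\lambda=(n)$ the nonzero coefficients of $a$ are
$$\hat a_\lambda=(-1)^s\Big(\frac1{n-\lambda_1}-\frac1{n-\lambda_2+1}\Big),\qquad\lambda=(\lambda_1,\lambda_2,1^s).$$
Thus $a$ has rank at most $2$, and $\sum_{\lambda_1\le N}|\hat a_\lambda|^2$ is a Riemann sum tending to the stated integral. The error in (3.2) is $O_\delta(H/n)$.

Put $\mathbf v=\sum_{\lambda_1\le N}\hat a_\lambda s_\lambda$, and write $\mathcal C=\sum c'_{\tau\eta}p_\tau(x)p_\eta(y)$. By (5.3),
$$q^{-n}\sum_f|v(f)|^2=\sum_{|\tau|=|\eta|}c'_{\tau\eta}\langle p_\tau^\perp\mathbf v,p_\eta^\perp\mathbf v\rangle,$$
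where $p_\tau^\perp$ is adjoint to multiplication by $p_\tau$.

Fix $\tau$ and $\eta$. For all but $O(n)$ of the relevant diagrams, a border strip of bounded size can be added within the support of $\mathbf v$ in exactly three ways: to either row, or to the column. By the Murnaghan–Nakayama rule and the factor $(-1)^s$, these enter with signs $+,+,-$. Their coefficients differ in modulus by $O(n^{-2})$. So each inner product has the same limit as $\|\mathbf v\|^2$.

Grouped by $|\tau|$, the series converges uniformly in $n$, by Lemma 5.1. Finally $\sum c'_{\tau\eta}=1$, because $\mathcal C$ is identically $1$ when $x$ and $y$ are single variables. ∎
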